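\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=23cm,centering]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{problem}[conjecture]{Problem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\PP}{\mathbb{P}}

\title{\bf\Large On the Kazhdan--Polishchuk conjecture and the order of $\tau$-critical hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a form of degree $d$, and let $t$ be the least codimension of a linear subspace of the hypersurface $f=0$. Kazhdan and Polishchuk conjectured that the intersection of all such subspaces of codimension $t$ has codimension bounded in terms of $t$ and $d$. They proved this for $d\leq3$ and for $t\leq2$.

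We prove the conjecture over every field, with the bound
$$\binom{t+d-1}{d-1}+\binom{t+d-2}{d-1}-1.$$
This is optimal up to an absolute constant factor for all $t$ and $d$. For cubics we also find the optimal leading constant. The proof uses partial intersections and truncated families of covers. The same approach applies to the corresponding problem for sets, raised by Gy\'arf\'as, Lehel and Tuza in 1982. For every $d\geq4$ and all large $t$, we show that a $d$-uniform $\tau$-critical hypergraph with covering number $t$ has at most $\binom{t+d-2}{d-1}+t+d-2$ vertices, and that exactly one hypergraph attains this bound.
\end{abstract}

\section{Introduction}
A classical theorem of Erd\H{o}s and Gallai \cite{EG} implies that if the minimum vertex covers of a graph have size $t$, then their union has size at most $2t$. The same question can be asked whenever there is a notion of cover: how much room do all the minimum covers occupy together? We study it for polynomials and for hypergraphs.

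Let $\K$ be a field, let $S=\K[x_1,\ldots,x_n]$, and let $S_i$ be the space of forms of degree $i$. A subspace $P\subseteq S_1$ is a \emph{cover} of a non-zero form $f$ if $f$ lies in the ideal $(P)$. Equivalently, $f$ restricts to the zero polynomial on the linear subspace defined by $P$. The least dimension $\tau(f)$ of a cover is the \emph{slice rank} of $f$. Write $U(f)$ for the sum of all covers of dimension $\tau(f)$. Then $\dim U(f)$ is the codimension of the intersection of all the largest linear subspaces of the hypersurface $f=0$. In their study of slice rank under field extensions, Kazhdan and Polishchuk proposed the following.

\begin{conjecture}[\cite{KP}]\label{conj}
For forms $f$ of degree $d$ with $\tau(f)=t$, the dimension of $U(f)$ is bounded by a function of $t$ and $d$ only.
\end{conjecture}

Let $c(d,t)$ be the supremum of $\dim U(f)$ over all such forms, in any number of variables and over any field. Kazhdan and Polishchuk \cite{KP} proved the conjecture for $d\leq3$ and for $t\leq2$. For cubics, Polishchuk and Wang \cite{PW} obtained the bound $t^2+(t+1)^2/4+t$. A related finiteness theorem for tensors over a finite field, with bounds depending on the field, is due to Karam \cite{Karam}.

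The version for sets is older. A \emph{cover} of a hypergraph $\cH$ is a set of vertices meeting every edge, and $\tau(\cH)$ is the least size of a cover. We call $\cH$ \emph{$\tau$-critical} if it has no isolated vertex and deleting any edge lowers $\tau$. Every vertex of such a hypergraph lies in a minimum cover. Let $v(d,t)$ be the largest number of vertices of a $d$-uniform $\tau$-critical hypergraph with $\tau=t$. Gy\'arf\'as, Lehel and Tuza \cite{GLT} showed that $v(d,t)$ has order $t^{d-1}$ for fixed $d$, and asked whether their construction is optimal. We follow the formulation in \cite{KL1}.

\begin{problem}[\cite{GLT}]\label{prob}
Is $v(d,t)=\binom{t+d-2}{d-1}+t+d-2$ for $t\geq d$, or at least asymptotically?
\end{problem}

Tuza \cite{Tuza} proved that $v(d,t)<\binom{t+d-1}{d-1}+\binom{t+d-2}{d-1}$, which is asymptotically twice the proposed value. The case $d=3$ goes back to Szemer\'edi and Petruska \cite{SP}, and its asymptotic form was established by K\'ezdy and Lehel \cite{KL2}. Our concern here is $d\geq4$.

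\subsection{Main results}
Our first theorem proves Conjecture \ref{conj} and determines $c(d,t)$ within a factor of six.

\begin{theorem}\label{thm:1}
Let $d\geq2$, and let $f$ be a non-zero form of degree $d$ over any field, with $\tau(f)=t$. Then
$$\dim U(f)\leq\binom{t+d-1}{d-1}+\binom{t+d-2}{d-1}-1.$$
Moreover, for all $d\geq2$ and $t\geq1$,
$$\frac13\binom{t+d-1}{d-1}<c(d,t)<2\binom{t+d-1}{d-1}.$$
\end{theorem}

Thus arbitrary forms obey the bound that Tuza found for hypergraphs. For cubics, the next result lowers the leading constant $5/4$ of \cite{PW} to its optimal value $1/2$.

\begin{theorem}\label{thm:2}
For all $t\geq1$, we have $\binom{t+2}{2}\leq c(3,t)\leq\binom{t+2}{2}+t-1$.
\end{theorem}

For hypergraphs the method gives the optimal leading constant in every uniformity. This answers the asymptotic question in Problem \ref{prob}.

\begin{theorem}\label{thm:3}
For all $d\geq2$ and $t\geq1$, we have $v(d,t)\leq\binom{t+d-1}{d-1}+t-1$. In particular, $v(d,t)=(1+o(1))\binom{t+d-2}{d-1}$ whenever $d\geq4$ and $t/d\to\infty$.
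\end{theorem}

To state the exact result, we define a hypergraph $\cH_a=\cH_a(d,t)$ for $1\leq a\leq d-1$. Take a set $X$ of size $t+a-1$. For each $a$-subset $A$ of $X$, form an edge $A\cup Y_A$, where the $Y_A$ are pairwise disjoint sets of $d-a$ new vertices.

\begin{theorem}\label{thm:4}
For every $d\geq4$ there is $t_0(d)$ such that, for $t\geq t_0(d)$,
$$v(d,t)=\binom{t+d-2}{d-1}+t+d-2.$$
Up to isomorphism, the only extremal hypergraph is $\cH_{d-1}$.
\end{theorem}

Suppose that a $d$-uniform hypergraph on $n$ vertices has clique number $n-t$. The complements of its maximum cliques are minimum covers of the hypergraph of non-edges, so they all lie in the vertex set of one $\tau$-critical subhypergraph. Hence the maximum cliques share at least $n-v(d,t)$ vertices. For $d\geq4$ and large $t$, this gives the extension of the Hajnal--Folkman lemma asked for in \cite{KL1}.

\begin{remark}
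We do not settle the exact form of Problem \ref{prob} for $d\leq t<t_0(d)$, and we do not estimate $t_0(d)$. For fixed $d\geq4$ and $t\to\infty$, our upper and lower bounds on $c(d,t)$ differ by a factor $2+o(1)$.
\end{remark}

\subsection{Our techniques}
Parts of our argument resemble an idea of Li, Lv and Wen \cite{LLW}. To bound $r$-cross intersecting families of subspaces, they form partial intersections and keep only the low-dimensional ones. If there are enough of these, then every cover of the truncated family is a cover of an original family \cite[Lemma 3.4]{LLW}. If there are not, a different estimate applies. We proceed as follows.

\begin{itemize}
\item\emph{Truncated partial intersections of ideals.} We list minimum covers $P_1,P_2,\ldots$ of $f$ and consider the forms of degree less than $d$ in $(P_1)\cap\cdots\cap(P_{j-1})$. A subspace that covers these forms and contains $P_j\cap(P_1+\cdots+P_{j-1})$ also covers $f$. So the truncated ideal must be large when $P_j$ brings many new directions. We distinguish two cases according to whether a form of degree at most $d-2$ is available. The counting uses a generic linear section, as in the proofs of set-pair inequalities by Lov\'asz \cite{Lovasz}, Frankl \cite{Frankl} and Alon \cite{Alon}.

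\item\emph{Partial intersections of exchangeable edges.} For Theorem \ref{thm:4} we look for edges that contain all vertices and overlap little. If this fails, we intersect the edges that can be exchanged for one another. Covering these intersections produces a cover of the hypergraph that is too small.

\item\emph{Order plus size of a set-pair system.} Deleting a private vertex from each chosen edge, much as in \cite{GLT}, leaves a set-pair system. We bound its number of sets plus its number of vertices by refining the random-order proof of Bollob\'as's theorem \cite{Katona}. Gy\'arf\'as and Lehel \cite{GL} proved such an inequality for $\tau$-critical graphs. Iarovikova, Kupavskii, Liu, Lobatskii and Shubin \cite{IKLLS} recently obtained asymptotic bounds of this kind, and a weak stability theorem, for the whole ground set of a set-pair system. We need an exact bound for one side of the system.
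\end{itemize}

\subsection{Organization}
Section \ref{sec:2} contains the standard tools and the constructions. Theorems \ref{thm:1}--\ref{thm:3} are proved in Section \ref{sec:3}, and Theorem \ref{thm:4} is proved in Section \ref{sec:4}.

\section{Preliminaries and constructions}\label{sec:2}
We write $E+y$ and $E-z$ for adding and removing one element. A \emph{$(k,b)$-system} is a finite family $\cM$ of $k$-sets in which every member $E$ has a set $T_E$ of size at most $b$ that is disjoint from $E$ and meets every other member. The union of its members is denoted by $V(\cM)$. A $d$-uniform $\tau$-critical hypergraph with $\tau=t$ is a $(d,t-1)$-system: take for $T_E$ a minimum cover of the other edges.

\begin{lemma}[\cite{Bollobas}]\label{lem:boll}
A $(k,b)$-system has at most $\binom{k+b}{k}$ members.
\end{lemma}

Let $R=\overline{\K}[w_1,\ldots,w_s]$, where $\overline{\K}$ is the algebraic closure of $\K$. A \emph{substitution in $s$ variables} is a $\K$-algebra homomorphism $\varphi:S\to R$ that sends each $x_i$ to a linear form. Substitutions form an affine space over $\overline{\K}$. A property holds for \emph{generic} $\varphi$ if it holds on a non-empty Zariski open set, so finitely many such properties can be imposed at once. For $Q\subseteq S_1$, let $(\varphi Q)$ be the ideal of $R$ generated by $\varphi(Q)$.

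\begin{lemma}\label{lem:generic}
Let $Q$ be a subspace of $S_1$, and let $g_1,\ldots,g_m\in S_i$ be linearly independent modulo $(Q)$. If $m+\dim Q\leq s$, then $\varphi(g_1),\ldots,\varphi(g_m)$ are linearly independent modulo $(\varphi Q)$ for a generic substitution $\varphi$ in $s$ variables.
\end{lemma}
\begin{proof}
We may assume that $Q=\langle x_1,\ldots,x_q\rangle$. The polynomials $g_a(0,\ldots,0,x_{q+1},\ldots,x_n)$ are linearly independent over $\K$, hence over $\overline{\K}$. So there are points $p_1,\ldots,p_m\in\overline{\K}^n$, with their first $q$ coordinates zero, such that the matrix $(g_a(p_c))$ is non-singular. Define $\varphi_0$ by
$$(x_1,\ldots,x_n)\mapsto(w_1,\ldots,w_q,0,\ldots,0)+\sum_{c=1}^m w_{q+c}\,p_c.$$
Let $N_0$ be the dimension of the degree $i$ part of $(w_1,\ldots,w_q)$. The space
$(\varphi Q)_i+\langle\varphi(g_1),\ldots,\varphi(g_m)\rangle$ has dimension $N_0+m$ at $\varphi=\varphi_0$. Its dimension is the rank of a matrix whose entries are polynomial in $\varphi$, so it is at least $N_0+m$ generically. Since $\dim(\varphi Q)_i\leq N_0$ for every $\varphi$, the lemma follows.
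\end{proof}

All our lower bounds come from the hypergraphs $\cH_a$. The hypergraph $\cH_{d-1}$ is the example of \cite{GLT}; for the associated cubic, compare \cite{KP,PW}. The degeneration used below is standard for slice rank \cite{ST}.

\begin{proposition}\label{prop:lower}
For $1\leq a\leq d-1$, the hypergraph $\cH_a$ is $\tau$-critical with $\tau=t$. Both $v(d,t)$ and $c(d,t)$ are at least
$$|V(\cH_a)|=(d-a)\binom{t+a-1}{a}+t+a-1.$$
\end{proposition}
\begin{proof}
In a cover, a vertex of $Y_A$ can be replaced by a vertex of $A$. A subset of $X$ is a cover exactly when it omits fewer than $a$ vertices of $X$. Hence $\tau(\cH_a)=t$. The $(t-1)$-set $X\setminus A$ meets every edge except $A\cup Y_A$, so $\cH_a$ is $\tau$-critical.

Take one variable for each vertex, and put $f=\sum_{E\in\cH_a}\prod_{v\in E}x_v$. Give the variables distinct real weights so that every monomial of $f$ has weight $1$. To do this, set aside one vertex of each $Y_A$, choose the other weights so that together with $1$ they are linearly independent over $\mathbb{Q}$, and solve for the rest.

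Let $P$ be a cover of $f$. By row reduction, $P$ has a basis $\{x_v-\lambda_v:v\in T\}$, where $\lambda_v$ is a combination of variables indexed outside $T$ and lighter than $x_v$. Substituting $\lambda_v$ for $x_v$, for all $v\in T$, sends $f$ to zero. Under this substitution an edge meeting $T$ produces only monomials of weight less than $1$, while the monomial of an edge missing $T$ is unchanged. Thus $T$ meets every edge, and $\dim P\geq t$. Conversely, the variables of each minimum cover of $\cH_a$ span a cover of $f$. So $\tau(f)=t$ and $U(f)$ contains every variable.
\end{proof}

\section{The span of the minimum covers}\label{sec:3}
\subsection{A joint estimate from partial intersections}
Let $P_1,\ldots,P_\ell$ be $t$-dimensional subspaces of $S_1$. Put $U_0=0$ and $I_0=S$, and for $1\leq j\leq\ell$ define
$$U_j=P_1+\cdots+P_j,\qquad I_j=(P_1)\cap\cdots\cap(P_j),\qquad Q_j=P_j\cap U_{j-1},\qquad m_j=t-\dim Q_j.$$
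Then $m_1=t$ and $\dim U_\ell=\sum_jm_j$. Let $\mathfrak m\subset S$ and $\mathfrak n\subset R$ be the ideals generated by the variables.

\begin{lemma}\label{lem:chain}
For every $j$, we have $I_j\subseteq(Q_j)+\mathfrak mI_{j-1}$.
\end{lemma}
\begin{proof}
Choose a basis of $S_1$ consisting of a basis $u$ of $U_{j-1}$, a basis $y=(y_1,\ldots,y_{m_j})$ of a complement of $Q_j$ in $P_j$, and further elements $z$. Expand $g\in I_j$ as
\begin{equation}\label{eq:expand}
g=\sum_{\alpha,\beta}y^\alpha z^\beta g_{\alpha\beta}(u).
\end{equation}
For $h<j$, the ideal $(P_h)$ is generated by linear forms in $u$, so it contains every $g_{\alpha\beta}$. Also $g\in(Q_j)+(y)$, and $Q_j$ consists of linear forms in $u$. Therefore
\begin{equation}\label{eq:coeff}
g_{\alpha\beta}\in I_{j-1}\quad\text{and}\quad g_{0\beta}\in(Q_j)\qquad\text{for all }\alpha,\beta.
\end{equation}
Thus $g_{00}\in(Q_j)$, and all other terms of \eqref{eq:expand} lie in $\mathfrak mI_{j-1}$.
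\end{proof}

Given a substitution $\varphi$ in $s$ variables, let $J_j$ be the ideal of $R$ generated by $\varphi(I_j)$, and set
$$\mu_{j,i}=\dim\left(\frac{(\varphi Q_j)+J_{j-1}}{(\varphi Q_j)+\mathfrak nJ_{j-1}}\right)_i.$$
This is the number of elements of degree $i$ in a minimal homogeneous generating set of the image of $J_{j-1}$ in $R/(\varphi Q_j)$.

\begin{lemma}\label{lem:joint}
For every substitution in $s\geq1$ variables and every $i\geq0$,
$$\sum_{j=1}^\ell\mu_{j,i}\leq\binom{s+i-1}{i}.$$
\end{lemma}
\begin{proof}
By Lemma \ref{lem:chain}, the quotient defining $\mu_{j,i}$ is a homomorphic image of $J_{j-1}/J_j$. Hence $\mu_{j,i}\leq\dim(J_{j-1})_i-\dim(J_j)_i$. The sum telescopes and is at most $\dim R_i$.
\end{proof}

\subsection{Covers of the truncated ideals}
Now let $f\in S_d$ have $\tau(f)=t$, and suppose that every $P_j$ is a cover of $f$. Then $f\in I_j$. By Lemma \ref{lem:chain}, a subspace that contains $Q_j$ and covers all forms of degree less than $d$ in $I_{j-1}$ is a cover of $f$. We need a refinement in which only the degrees up to $d-2$ are covered.

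\begin{lemma}\label{lem:trunc}
Let $Q$ be a subspace with $Q_j\subseteq Q\subseteq S_1$ and $\dim Q<t$. Suppose that $(Q)$ contains all forms of degree at most $d-2$ in $I_{j-1}$. Then $I_{j-1}$ contains $t-\dim Q$ forms of degree $d-1$ that are linearly independent modulo $(Q)$.
\end{lemma}
\begin{proof}
Expand $f$ as in \eqref{eq:expand}. By \eqref{eq:coeff}, the terms with $\alpha=0$ lie in $(Q)$. So do the terms with $|\alpha|+|\beta|\geq2$, since their coefficients have degree at most $d-2$. Hence
$$f\equiv\sum_{a=1}^{m_j}y_ag_a\pmod{(Q)},\qquad g_a\in(I_{j-1})_{d-1}.$$
Let $h_1,\ldots,h_\rho$ be a maximal subfamily of the $g_a$ that is linearly independent modulo $(Q)$. Then $f\equiv\sum_{c\leq\rho}y'_ch_c$ for some linear forms $y'_c$. So $Q+\langle y'_1,\ldots,y'_\rho\rangle$ is a cover of $f$, and $\dim Q+\rho\geq t$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:1}, \ref{thm:2} and \ref{thm:3}}
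\begin{proof}[\bf Proof of Theorem \ref{thm:1}]
Choose minimum covers $P_1,\ldots,P_\ell$ with $U_\ell=U(f)$ and all $m_j\geq1$. Call $j$ \emph{low} if $I_{j-1}$ contains a form of degree at most $d-2$ outside $(Q_j)$, and \emph{high} otherwise. Constants are allowed here, so $j=1$ is low.

\medskip\noindent\textbf{Case 1.} The low indices.

Fix $1\leq s\leq t$ and a generic substitution in $s$ variables. Suppose that $j$ is low and $\dim Q_j<s$. By Lemma \ref{lem:generic} with $m=1$, the image of $J_{j-1}$ in $R/(\varphi Q_j)$ contains a non-zero form of degree at most $d-2$. Hence $\sum_{i\leq d-2}\mu_{j,i}\geq1$. By Lemma \ref{lem:joint}, the number of such $j$ is at most
$$\sum_{i=0}^{d-2}\binom{s+i-1}{i}=\binom{s+d-2}{d-2}.$$
Each $j$ satisfies $\dim Q_j<s\leq t$ for exactly $m_j$ values of $s$. Therefore
\begin{equation}\label{eq:low}
\sum_{j\text{ low}}m_j\leq\sum_{s=1}^t\binom{s+d-2}{d-2}=\binom{t+d-1}{d-1}-1.
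\end{equation}

\noindent\textbf{Case 2.} The high indices.

Fix a generic substitution in $t$ variables, and let $j$ be high. By Lemma \ref{lem:trunc} with $Q=Q_j$ and Lemma \ref{lem:generic}, the ideal $J_{j-1}$ contains $m_j$ forms of degree $d-1$ that are independent modulo $(\varphi Q_j)$. Since $j$ is high, $(\mathfrak nJ_{j-1})_{d-1}\subseteq(\varphi Q_j)$. Thus $\mu_{j,d-1}\geq m_j$, and Lemma \ref{lem:joint} gives
\begin{equation}\label{eq:high}
\sum_{j\text{ high}}m_j\leq\binom{t+d-2}{d-1}.
\end{equation}
Adding \eqref{eq:low} and \eqref{eq:high} proves both upper bounds.

For the lower bound, choose a random subset $Y$ of a $(t+d-1)$-set by keeping each element independently with probability $1/t$. A given $t$-subset meets $Y$ in exactly one element with probability $(1-1/t)^{t-1}>1/3$, read as $1$ when $t=1$. So some $Y$ has this property for more than a third of the $t$-subsets. Writing $|Y|=d-a$, we have $0\leq a\leq d-1$ and
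$$(d-a)\binom{t+a-1}{t-1}>\frac13\binom{t+d-1}{t}.$$
If $a\geq1$, the left side is at most $|V(\cH_a)|$. If $a=0$, it equals $d\leq dt=|V(\cH_1)|$. Proposition \ref{prop:lower} completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:2}]
The lower bound is Proposition \ref{prop:lower} with $a=2$. For the upper bound, choose the $P_j$ as above and take a generic substitution in $t$ variables. Let $j\geq2$, so that $I_{j-1}$ contains no non-zero constant. Put $Q=Q_j+(I_{j-1})_1$ and $\kappa=\dim Q-\dim Q_j$. Lemma \ref{lem:generic} gives $\mu_{j,1}\geq\min\{\kappa,m_j\}$.

Suppose that $\kappa<m_j$. By Lemmas \ref{lem:trunc} and \ref{lem:generic}, the ideal $J_{j-1}$ contains $t-\dim Q=m_j-\kappa$ quadrics that are independent modulo $(\varphi Q)$. The ideals $(\varphi Q)$ and $(\varphi Q_j)+\mathfrak nJ_{j-1}$ agree in degree two, so $\mu_{j,2}\geq m_j-\kappa$.

In either case $\mu_{j,1}+\mu_{j,2}\geq m_j$. By Lemma \ref{lem:joint},
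$$\dim U(f)=t+\sum_{j\geq2}m_j\leq t+t+\binom{t+1}{2}=\binom{t+2}{2}+t-1.\qedhere$$
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:3}]
Let $\cH$ be $d$-uniform and $\tau$-critical with $\tau=t$, and let $T_1,\ldots,T_\ell$ be minimum covers whose union is $V(\cH)$. Work over $\mathbb{C}$ with one variable for each vertex. Put $P_j=\langle x_v:v\in T_j\rangle$, and take a generic substitution in $t$ variables.

Fix $j\geq2$ and let $W=T_1\cup\cdots\cup T_{j-1}$. Let $I'$ be generated by $Q_j$ and the monomials of degree at most $d-1$ in the monomial ideal $I_{j-1}$. We claim that every edge $E$ has $\prod_{v\in E}x_v\in I'$. If $E\subseteq W$, then $E$ meets $T_j\cap W$, whose variables span $Q_j$. Otherwise $E\cap W$ has at most $d-1$ elements and meets each of $T_1,\ldots,T_{j-1}$, so its monomial lies in $I'$. This proves the claim.

It follows that the zero set of $I'$ is a union of coordinate subspaces, each defined by a cover of $\cH$ and so of codimension at least $t$. As $\varphi$ is generic, the forms in $\varphi(I')$ have no common zero in $\mathbb{C}^t\setminus\{0\}$. By Krull's height theorem, the ideal they generate needs at least $t$ generators. It is generated by $\dim Q_j$ linear forms and $\sum_{i=1}^{d-1}\mu_{j,i}$ further forms. Hence $\sum_{i=1}^{d-1}\mu_{j,i}\geq m_j$, and Lemma \ref{lem:joint} yields
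$$|V(\cH)|=t+\sum_{j\geq2}m_j\leq t+\sum_{i=1}^{d-1}\binom{t+i-1}{i}=\binom{t+d-1}{d-1}+t-1.$$
The asymptotic statement follows from Proposition \ref{prop:lower} and $\binom{t+d-1}{d-1}=\frac{t+d-1}{t}\binom{t+d-2}{d-1}$.
\end{proof}

\section{Extremal $\tau$-critical hypergraphs}\label{sec:4}
Throughout this section $d\geq4$, and we put
$$k=d-1,\qquad b=t-1,\qquad N=\binom{k+b}{k}.$$

\subsection{A reduction via partial intersections}
A \emph{block} of a $d$-uniform hypergraph $\cH$ is a $(d+1)$-set all of whose $d$-subsets are edges. A family of edges and blocks is \emph{admissible} if any two of its edges share at most $d-2$ vertices and each of its blocks is disjoint from all other members.

\begin{lemma}\label{lem:span}
If every vertex of $\cH$ lies in a minimum cover, then some admissible family has union $V(\cH)$.
\end{lemma}
\begin{proof}
Call an admissible family \emph{optimal} if its union is as large as possible, and call the vertices outside its union \emph{free}. Suppose that optimal families have free vertices.

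\medskip\noindent\textbf{Claim 1.} Let $\cF$ be optimal, let $w$ be free, and let $E$ be an edge containing $w$. Then $E-w\subseteq F$ for some edge $F\in\cF$. Replacing $F$ by $E$ gives an optimal family in which the vertex of $F\setminus E$ is free.

\smallskip
Suppose that $E$ meets a block of $\cF$. Replace each block $B$ that meets $E$ by an edge $B-x$ with $x\in B\cap E$, and add $E$. Then $E$ has at least two vertices outside each other member, so the new family is admissible. Its union is larger, a contradiction. Thus $E$ misses all blocks of $\cF$. Since $E$ cannot be added to $\cF$, some edge $F\in\cF$ contains $E-w$. Replacing $F$ by $E$ preserves admissibility and gains $w$, so it must lose the vertex of $F\setminus E$. This proves Claim 1.

\medskip
Call this replacement a \emph{swap}. Swaps are reversible. List the edges of one optimal family as $(F_1,\ldots,F_s)$, and let each swap put the new edge in the position of the old one. Let $\mathcal C$ be the set of ordered families reachable by swaps, and let $Z$ be the set of vertices that are free in at least one of them.

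A swap changes the degrees of just two vertices, both in $Z$, and only between $0$ and $1$. Hence each vertex of $Z$ lies in at most one member of each family in $\mathcal C$. Also, $G_i=F_i\setminus Z$ is the same for all families in $\mathcal C$. It is the intersection of all edges that occur in position $i$.

\medskip\noindent\textbf{Claim 2.} Every $G_i$ is non-empty.

\smallskip
Suppose that $G_i=\varnothing$. Then the edge in position $i$ always lies in $Z$, so it is disjoint from the other members. Walk through all of $\mathcal C$ by swaps, and let $E_0,E_1,\ldots$ be the edges in position $i$, recorded whenever that edge changes. Take the least $m$ with $E_0\cap\cdots\cap E_m=\varnothing$, and pick $w\in E_0\cap\cdots\cap E_{m-1}$. Just after $E_m$ replaces $E_{m-1}$, the vertex $w$ is free. By Claim 1, every edge that contains $w$ and meets $E_m$ lies in $B=E_m+w$.

Consecutive edges $E_{a-1}$ and $E_a$ share $d-1\geq2$ vertices. So backward induction gives $E_a\subseteq B$ for all $a\leq m$. These edges have empty intersection, and hence they include every $d$-subset of $B$. Thus $B$ is a block. Replacing $E_m$ by $B$ contradicts optimality, which proves Claim 2.

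\medskip
Now take $w\in Z$, a minimum cover $T$ containing $w$, and a family in $\mathcal C$ in which $w$ is free. If $G_i\cap T=\varnothing$, then its edge $F_i$ contains a vertex of $(T\cap Z)-w$. These vertices are distinct for distinct $i$. Add to $T\setminus Z$ one vertex of each such $G_i$. The resulting set $T'$ is smaller than $T$. It meets every $G_i$ and every edge disjoint from $Z$. By Claim 1, each edge that meets $Z$ occurs in some position, and so contains some $G_i$. Therefore $T'$ is a cover of $\cH$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:reduce}
Let $\cH$ be $d$-uniform and $\tau$-critical with $\tau=t$. There is a $(k,b)$-system $\cM$ with
$$|V(\cH)|\leq|\cM|+|V(\cM)|.$$
It can be chosen so that, if equality holds and $\cM$ consists of all $k$-subsets of a $(k+b)$-set, then $\cH\cong\cH_{d-1}$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:span}, there is an inclusion-minimal admissible family $\cF$ with union $V(\cH)$. Let it have $q$ blocks. Each edge $F\in\cF$ has a vertex $v_F$ in no other member. By admissibility the $k$-sets $F-v_F$ are distinct. Let $\cM_0$ be the family of these sets. Then
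$$|V(\cH)|=q(d+1)+|\cM_0|+|V(\cM_0)|.$$

For an edge $F\in\cF$, take a $b$-set that misses $F$ and meets all other edges of $\cH$. It has at least two vertices in each block of $\cF$. Delete its vertices in these blocks, and replace each $v_{F'}$ in it by a vertex of $(F'-v_{F'})\setminus F$. We obtain a set of size at most $b-2q$ that misses $F-v_F$ and meets every other member of $\cM_0$. In particular, $\cM_0$ has a cover of size at most $b+1-2q$. This is also true if $\cM_0$ is empty, since $2q\leq t$.

Form $\cM$ by adding to $\cM_0$ a collection of $2q$ disjoint $k$-sets on new vertices. The preceding paragraph shows that $\cM$ is a $(k,b)$-system. The new sets contribute $2qd$ to $|\cM|+|V(\cM)|$. So the inequality holds, and it is strict unless $q=0$.

If $q=0$ and $\cM$ is complete on $k+b$ vertices, then $\cF\cong\cH_{d-1}$. In that case $\tau(\cF)=t$, and criticality gives $\cH=\cF$.
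\end{proof}

\subsection{Order plus size of a set-pair system}
Let $\cM$ be a $(k,b)$-system with $b\geq1$, and put $\Delta=N-|\cM|\geq0$. Adding elements from outside $V(\cM)$, we may assume that $|T_E|=b$ for all $E$. Write $C_E=E\cup T_E$. We repeatedly use the following consequence of the definition:
\begin{equation}\label{eq:near}
\text{if }E\in\cM,\ z\in E,\ y\notin E\text{ and }E-z+y\in\cM,\text{ then }y\in T_E.
\end{equation}
The first lemma will control the vertices of large degree.

\begin{lemma}\label{lem:stab}
There is $K=K(k)\geq1$ such that some $(k+b)$-set contains all but at most $K\Delta$ members of $\cM$.
\end{lemma}
\begin{proof}
We may assume that $|\cM|\geq N/2$, since otherwise $|\cM|\leq\Delta$. Implicit constants depend only on $k$. A \emph{gap} is a triple $(E,z,y)$ with $E\in\cM$, $z\in E$, $y\in T_E$ and $E-z+y\notin\cM$. We first show that there are $O(b\Delta)$ gaps.

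Order $\bigcup_EC_E$ uniformly at random. A member is \emph{completed} at its last element. If all of $F$ precedes all of $T_F$, then $F$ is completed strictly before every other member. These events are therefore disjoint, and each has probability $1/N$. Let $\mathsf O$ be the event that none of them occurs. Then $\PP(\mathsf O)=\Delta/N$.

Fix a gap $(E,z,y)$, and consider the members $F$ with $F\cap C_E\subseteq E-z+y$. Each has a vertex outside $C_E$, because $E-z+y\notin\cM$. For each trace $F\cap C_E$ that occurs, choose one such $F$, and take $T_F\setminus C_E$ together with one vertex of $F\setminus C_E$. Let $W$ be the union of these sets, so that $|W|\leq2^k(b+1)$. Any other member with the same trace as $F$ meets $T_F$ outside $C_E$. Hence $W$ meets all the members under consideration.

Let $\mathsf B(E,z,y)$ be the event that the first $k+1$ elements of $C_E\cup W$ form $E+y$, with $z$ last among them. Its probability is $\Omega(b^{-k-1})$. On this event no member is completed before $z$, the member $E$ is completed at $z$, and $y\in T_E$ precedes $z$. Thus $\mathsf B(E,z,y)\subseteq\mathsf O$.

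An ordering belongs to at most $k+1$ of these events. Indeed, it determines $z$ as the first place where a member is completed. Let $X$ be the initial segment ending at $z$. Each relevant $E$ satisfies $E\subseteq X$ and $T_E\cap X=\{y\}$. So $E$ determines $y$, and the relevant members form a $(k,1)$-system, to which Lemma \ref{lem:boll} applies. Hence the number of gaps is $O(b^{k+1}\Delta/N)=O(b\Delta)$.

Next we count pairs $(E,A)$ in which $E\in\cM$ and $A\notin\cM$ is a $k$-subset of $C_E$. Given such a pair, choose a $k$-set $A'\notin\cM$ with $E\cap A\subseteq A'\subseteq E\cup A$ for which $i=|A'\setminus E|\geq1$ is least. Pick $y\in A'\setminus E$ and $z\in E\setminus A'$. By minimality, $F=A'-y+z$ belongs to $\cM$, and it is joined to $E$ by $i-1$ single-element exchanges within $\cM$.

We have $y\in T_F$. This is clear if $i=1$, as then $F=E$. If $i\geq2$, take $y'\in F\setminus E$; then $F-y'+y\in\cM$ by minimality, and \eqref{eq:near} applies. So $(F,z,y)$ is a gap, and it determines $A'$.

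Given the gap and $i$, there are at most $(kb)^{i-1}$ choices for $E$, by \eqref{eq:near}. There are then $O(b^{k-i})$ choices for $A$, since $A'\setminus E\subseteq A\subseteq C_E$. The number of pairs is therefore $O(b^k\Delta)=O(|\cM|\Delta)$. So for some $E$, only $O(\Delta)$ of the $N$ $k$-subsets of $C_E$ are missing from $\cM$. As $|\cM|\leq N$, only $O(\Delta)$ members fail to lie in $C_E$.
\end{proof}

For vertices of bounded degree an unspecified constant is not enough. We obtain a good constant by biasing the random order in their favour.

\begin{lemma}\label{lem:light}
Fix $k\geq3$ and $D\geq1$. Let $L$ be the set of vertices of $V(\cM)$ that lie in at most $D$ members. If $b$ is sufficiently large in terms of $k$ and $D$, then $\Delta\geq1.02\,|L|$.
\end{lemma}
\begin{proof}
All error terms depend only on $k$ and $D$, and $b\to\infty$. Put $\varepsilon=1/1000$ and $\lambda=k(1-2\varepsilon)$. Give each element of $\bigcup_EC_E$ an exponential clock, of rate $\lambda$ on $L$ and rate $1$ elsewhere. Give each $v\in L$ an auxiliary clock $v^*$ of rate $\varepsilon$. All clocks are independent.

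A member is completed when the clocks of all its vertices have rung; auxiliary clocks play no part in this. The first member completed \emph{wins}. In a tie, prefer a member disjoint from $L$. If there is none, prefer one whose earliest vertex in $L$ is earliest. Break any remaining tie by a fixed rule. If $p_E$ is the probability that $E$ wins, then $\sum_Ep_E\leq1$.

Put $\ell_E=|T_E\cap L|$ and $T_E^*=(T_E\setminus L)\cup\{v^*:v\in T_E\cap L\}$. The total rate of $T_E^*$ is
$$\sigma_E=b-(1-\varepsilon)\ell_E\in[\varepsilon b,b].$$
Let $\mathsf G_E$ be the event that $E$ is completed before any clock of $T_E^*$ rings. Call $F\neq E$ a \emph{rival} of $E$ if it is completed no later than $E$. On $\mathsf G_E$, a rival must meet $T_E\cap L$, so there are at most $D\ell_E$ candidates. If $F$ is a rival on $\mathsf G_E$, then all of $E\cup F$ precedes $T_E^*$. Hence
\begin{equation}\label{eq:rival}
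\PP(\mathsf G_E,\ F\text{ is a rival})=O\bigl(b^{-k-|F\setminus E|}\bigr).
\end{equation}
Call $F$ \emph{near} if $|F\setminus E|=1$, and \emph{far} otherwise. Then
\begin{equation}\label{eq:far}
\PP(\mathsf G_E,\ E\text{ has a far rival})=O(\ell_Eb^{-k-2}).
\end{equation}
For a $(k-1)$-set $G$, let $L(G)=\{u\in L:G+u\in\cM\}$. We estimate $p_E$ in three cases.

\medskip\noindent\textbf{Case 1.} $E\cap L=\varnothing$.

Suppose that $z$ is the last vertex of $E$, that $E$ precedes $T_E^*\cup L(E-z)$, and that there is no far rival. Then every rival contains $z$ and meets $L$, so $E$ wins. The probability that $k$ clocks of rate $1$ all precede a clock of rate $x$ is $\psi(x)=k!/((x+1)\cdots(x+k))$. By symmetry and \eqref{eq:far},
$$p_E\geq\frac1k\sum_{z\in E}\psi\bigl(\sigma_E+\lambda|L(E-z)|\bigr)-O(\ell_Eb^{-k-2}).$$
Put $\rho_E=\sum_{\{z,z'\}}|L(E-z)\cap L(E-z')|$, where the sum is over the $2$-subsets of $E$. By \eqref{eq:near}, each $L(E-z)$ lies in $T_E\cap L$, so $\sum_z|L(E-z)|\leq\ell_E+\rho_E$. The mean of the $k$ arguments of $\psi$ is thus at most $b-\varepsilon\ell_E+\rho_E$. The function $\psi$ is convex and decreasing, with $\psi(b)=1/N$ and $|\psi'(b)|=\Theta(b^{-k-1})$. So for large $b$,
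\begin{equation}\label{eq:case1}
p_E\geq\frac1N+|\psi'(b)|(\varepsilon\ell_E-\rho_E)-O(\ell_Eb^{-k-2})\geq\frac{1-O(\rho_E/b)}{N}.
\end{equation}
A vertex $u$ and the two members $E-z+u$ and $E-z'+u$ determine $E$. Hence the sum of $\rho_E$ over all members in this case is at most $D^2|L|$.

\medskip\noindent\textbf{Case 2.} $E\cap L=\{v\}$.

Put $G=E-v$ and $a=|L(G)|$. By \eqref{eq:near}, we have $1\leq a\leq\ell_E+1\leq b+1$. Suppose that $\mathsf G_E$ holds and that $v$ rings first in $L(G)$. Then $E$ beats every rival of the form $G+u$. Every other near member contains $v$, so there are at most $D$ of them. Let $\theta$ be exponential with rate $\sigma_E$. By \eqref{eq:rival} and \eqref{eq:far},
$$p_E\geq\frac1a\,\mathbb{E}\left[(1-e^{-\theta})^{k-1}(1-e^{-\lambda a\theta})\right]-O(b^{-k-1}).$$
Set $s=b+k+1-(1-2\varepsilon)a$ and $y=\lambda a/s$. Then $s-k\geq\sigma_E\geq\varepsilon b$. Raising the rate of $\theta$ to $s-k$ can only lower the expectation. Using $(1-e^{-\theta})^{k-1}\geq\theta^{k-1}e^{-k\theta}$ and integrating, we see that the expectation is at least
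$$(s-k)(k-1)!\,s^{-k}\bigl(1-(1+y)^{-k}\bigr).$$
Since $1/a=(1-2\varepsilon)k/(sy)$ and $s(1+y/k)=b+k+1$, it follows that
$$Np_E\geq(1-2\varepsilon-o(1))\,h_k(y)-o(1),\qquad\text{where}\quad h_k(y)=\Bigl(1+\frac yk\Bigr)^k\,\frac{1-(1+y)^{-k}}{y}.$$
Both factors of $h_k(y)$ increase with $k$, so $h_k(y)\geq h_3(y)$. Moreover, for $y>0$,
\begin{align*}
(1+y)^3\bigl(27h_3(y)-55\bigr)&=(3+y)^3(y^2+3y+3)-55(1+y)^3\\
&=y^5+(12y^4-30y^2+19)+(2y^3-3y+7)>0,
\end{align*}
as each of the three summands is positive. Since $0.998\cdot55/27>2.03$, we get $Np_E\geq2.03$ for large $b$.

\medskip\noindent\textbf{Case 3.} $|E\cap L|=i\geq2$.

Every near member meets $E\cap L$, so there are at most $kD$ of them. By \eqref{eq:rival} and \eqref{eq:far}, we have $p_E\geq\PP(\mathsf G_E)-O(b^{-k-1})$. Since $\sigma_E\leq b$, we also have $\PP(\mathsf G_E)\geq(1-o(1))\lambda^ik!/b^k$. As $\lambda>2.9$, this gives $Np_E\geq\lambda^i-o(1)\geq1+1.03\,i$.

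\medskip
In Cases 2 and 3 we have shown that $Np_E\geq1+1.03\,|E\cap L|$. Every vertex of $L$ lies in a member. Summing over $\cM$ and using \eqref{eq:case1}, we obtain
$$N\geq|\cM|+1.03\,|L|-O(|L|/b)\geq|\cM|+1.02\,|L|.\qedhere$$
\end{proof}

\begin{proposition}\label{prop:system}
Let $k\geq3$, and let $b$ be sufficiently large in terms of $k$. Every $(k,b)$-system $\cM$ satisfies
$$|\cM|+|V(\cM)|\leq\binom{k+b}{k}+k+b.$$
Equality holds only if $\cM$ consists of all $k$-subsets of a $(k+b)$-set.
\end{proposition}
\begin{proof}
Let $K$ and the $(k+b)$-set $C$ be given by Lemma \ref{lem:stab}, and put $D=100kK$. The degrees of the vertices outside $C$ sum to at most $kK\Delta$. So at most $\Delta/100$ of these vertices have degree greater than $D$. By Lemma \ref{lem:light},
$$|V(\cM)|\leq k+b+\frac{\Delta}{100}+\frac{\Delta}{1.02}\leq k+b+0.995\,\Delta.$$
Adding $|\cM|=N-\Delta$ proves the inequality. Equality forces $\Delta=0$ and $|V(\cM)|=k+b$.
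\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:4}]
Let $\cH$ be $d$-uniform and $\tau$-critical with $\tau=t$, where $t$ is large. By Lemma \ref{lem:reduce} and Proposition \ref{prop:system},
$$|V(\cH)|\leq\binom{k+b}{k}+k+b=\binom{t+d-2}{d-1}+t+d-2,$$
and equality implies $\cH\cong\cH_{d-1}$. By Proposition \ref{prop:lower}, this hypergraph attains the bound.
\end{proof}

\end{document}
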